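\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cg}{c_{\mathrm g}}
\newcommand{\crand}{c_{\mathrm r}}
\DeclareMathOperator{\HCS}{HCS}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Homotopic curve shortening converges to the\\ affine curve-shortening flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Homotopic curve shortening (HCS) is a discrete process that shortens a closed curve in the presence of point obstacles. Avvakumov and Nivasch, who introduced it, conjectured that it converges to the affine curve-shortening flow (ACSF) when the obstacles form a fine grid or a dense random set. Convergence was known for convex curves among random obstacles (Calder and Smart, 2020), and on the grid for parabolas whose axis has a rational direction (Rote, R\"uber and Saghafian, 2024).

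We prove both conjectures. The curve may be non-convex, may intersect itself, and may start with corners. The convergence is uniform in time in the Fr\'echet distance, and it continues through singular times at which the curve has only corners and cusps like that of $y^2=x^3$.

As a consequence we prove the grid-peeling conjecture of Eppstein, Har-Peled and Nivasch for all convex regions. We also show that the points of $(\Z/n)^2$ in a convex body form $(\cg T^*+o(1))n^{4/3}$ convex layers, where $T^*$ is the collapse time of the body under ACSF and $\cg=(\pi^2/(2\zeta(3)))^{1/3}$.
\end{abstract}

\section{Introduction}

A \emph{curve} is a continuous map $\R/\Z\to\R^2$, which we usually write as a $1$-periodic map on $\R$. A \emph{polygon} is a piecewise-linear curve. Both may intersect themselves. The \emph{Fr\'echet distance} $d(\gamma,\delta)$ is the infimum of the uniform distance between $\gamma$ and $\delta$ over orientation-preserving reparametrizations. By \emph{coordinates} we mean Cartesian coordinates $(x,y)$ with any origin, direction and orientation. Cube roots are real.

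\subsection{Homotopic curve shortening}

Let $P\subset\R^2$ be a locally finite set of \emph{obstacles}, and let $\gamma$ be a polygon. We count every visit of $\gamma$ to an obstacle as a vertex, and call the visit \emph{nailed} if $\gamma$ passes straight through. One step of \emph{homotopic curve shortening}~\cite{AN} has two parts.
\begin{enumerate}
\item Every visit that is not nailed is removed by a small shortcut across its corner.
\item The nailed visits are held fixed, and each path between consecutive ones is replaced by the shortest path homotopic to it in $\R^2\setminus P$ (this path may touch obstacles). If no visit is nailed, the same is done to the whole closed curve.
\end{enumerate}
The result $\HCS_P(\gamma)$ has all its vertices in $P$. The process ends when the curve is a point. In~\cite{AN} the vertices of $\gamma$ also lie in $P$, but the definition does not need this. If $\gamma$ avoids $P$, then $\HCS_P(\gamma)$ is the shortest curve homotopic to $\gamma$.

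\subsection{The affine curve-shortening flow}

Under the ACSF~\cite{AGLM,ST}, a curve of curvature $\kappa$ moves with normal velocity $\kappa^{1/3}$. In any coordinates, a moving graph $y=u(x,t)$ follows the flow if and only if
\begin{equation}\label{eq_pde}
u_t=(u_{xx})^{1/3}.
\end{equation}
Ellipses shrink homothetically, and parabolas move by translation. Angenent, Sapiro and Tannenbaum~\cite{AST} proved that a smooth simple curve has a classical evolution that lasts until the curve collapses to a point. Andrews~\cite{An96,An00} proved that every convex body $M$ has a unique evolution $M_t$ that is smooth for $t>0$ and tends to $M$ as $t\to0$, and that it too ends in a point. For an unbounded closed convex region $M$, we let $M_t$ be the closure of the union of the sets $(M')_t$ over all convex bodies $M'\subset M$.

\subsection{Relation to the convex-layer decomposition}

The \emph{peels} of a convex region $M$ are the sets
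\[
K_0(M)=\conv(P\cap M),\qquad K_{m+1}(M)=\conv\{p\in P\cap K_m(M): p\text{ is not extreme in }K_m(M)\}.
\]
They grow with $M$ and with $P$. If $K_m$ is bounded and has interior points, then HCS takes $\partial K_m$ to $\partial K_{m+1}$~\cite{AN}. So HCS extends the convex-layer decomposition to arbitrary curves.

Har-Peled and Lidick\'y~\cite{HL} showed that the $n\times n$ grid has $\Theta(n^{4/3})$ convex layers; Yan~\cite{Yan} recently found the order of magnitude in all dimensions. Eppstein, Har-Peled and Nivasch~\cite{EHN} conjectured that for $P=(\Z/n)^2$ and every convex region $M$, the peel with index $\cg tn^{4/3}$ tends to $M_t$, for a constant $\cg\approx1.6$. Rote, R\"uber and Saghafian~\cite{RRS} proved this for parabolas whose axis has a rational direction, and found the value
\[
\cg=\bigl(\pi^2/(2\zeta(3))\bigr)^{1/3}=1.6012\ldots.
\]
Calder and Smart~\cite{CS} proved the analogous statement for random points in a bounded convex region. Their constant $\crand$ is not known exactly; simulations suggest $4/3$.

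Avvakumov and Nivasch~\cite[Conjectures 1 and 2]{AN} conjectured that the same limits hold for HCS on general curves. Namely, suppose the ACSF of $\delta$ is defined at time $t$, and start HCS from the shortest curve homotopic to $\delta$. Then the result of $\lfloor ctn^{4/3}\rfloor$ steps should tend to $\delta_t$ in the Fr\'echet distance, with $c=\cg$ for the grid and $c=\crand$ for random obstacles of density $n^2$. They proved that HCS shares several monotonicity properties with ACSF. To our knowledge, convergence was not known for any non-convex curve, nor on the grid for any closed curve.

\subsection{Our contribution}

We prove the two conjectures of~\cite{AN} and the conjecture of~\cite{EHN}. The theorems of~\cite{RRS} for parabolas and of~\cite{CS} for discs are inputs to the proof: they give the speed of the discrete process on model shapes.

The proof has three parts. First, we show that a single branch of an HCS curve obeys a local comparison principle with the peels of a convex set, from either side. Second, we deduce that every limit of HCS satisfies~\eqref{eq_pde} in a weak sense. Here we follow the method of Barles and Souganidis~\cite{BS} for monotone schemes, with weak solutions that are closed sets, as in Ilmanen~\cite{Il}. Viscosity solutions were first applied to peeling in~\cite{CS}. Third, we prove that the weak limit is unique. The difficulty is that the curve is a graph only locally, in varying directions, and that the cube root is not Lipschitz at $0$. We overcome it by showing that the gap between two solutions contracts wherever the initial curve is not straight.

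\paragraph{Organization of this paper.} Section~\ref{sec_results} states the results, Section~\ref{sec_proofs} proves them, and Section~\ref{sec_disc} lists what remains open. Appendix~\ref{app} derives the facts we need about the two obstacle models from known theorems.

\section{Convergence of homotopic curve shortening}\label{sec_results}

A curve $\delta$ is \emph{tame} if every parameter has a neighborhood on which, in suitable coordinates, $x\circ\delta$ is strictly increasing, and the resulting arc is the graph of a function that is locally Lipschitz on a dense open set. Weakly monotone reparametrizations of such curves are also called tame. Examples are $C^1$ immersed curves, polygons without U-turns, and boundaries of convex bodies. Cusps like that of $y^2=x^3$ are allowed, since this curve is a graph over the $y$-axis. There is no condition on self-intersections.

Let $\delta_t(s)$ be continuous in $(s,t)\in\R/\Z\times[0,T]$. Call a time $t_0\in(0,T)$ \emph{classical} if near each $(s_0,t_0)$, in suitable coordinates, $\delta_t$ runs injectively along the graph of $u(\cdot,t)$, where $u,u_x,u_{xx},u_t$ are continuous and satisfy~\eqref{eq_pde}. We call $(\delta_t)$ a \emph{flow} if every $\delta_t$ is tame and all but finitely many times are classical. In particular, every ACSF of immersed $C^2$ curves is a flow.

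We consider two obstacle models.
\begin{itemize}
\item In the \emph{grid model}, $P_n=(\Z/n)^2$ and $N=\cg n^{4/3}$.
\item In the \emph{random model}, $P_n$ consists of $\lfloor An^2\rfloor$ independent uniform points in a convex region $R$ of area $A$, and $N=\crand n^{4/3}$. The dependence between different $n$ is arbitrary. Initial polygons are required to lie in $R$.
\end{itemize}

\begin{theorem}\label{thm_main}
The following holds in the grid model, and almost surely in the random model. For every flow $(\delta_t)_{0\le t\le T}$ and all polygons $\gamma_n$ with $d(\gamma_n,\delta_0)\to0$,
\[
\max_{0\le m\le TN}\ d\bigl(\HCS_{P_n}^{(m)}(\gamma_n),\,\delta_{m/N}\bigr)\longrightarrow0\qquad\text{as }n\to\infty.
\]
\end{theorem}

This contains Conjectures 1 and 2 of~\cite{AN}. Indeed, if $\delta_0$ avoids $P_n$, choose an inscribed polygon that is homotopic to $\delta_0$ and within distance $1/n$ of it. One HCS step turns this polygon into the shortest curve homotopic to $\delta_0$. By the case $m=1$ of the theorem these shortest curves tend to $\delta_0$, so they may serve as $\gamma_n$. If $\delta_0$ meets $P_n$, any perturbation that tends to $0$ will do. The deterministic bound $\eps(n)\to0$ in Conjecture 2 follows from almost sure convergence by Egorov's theorem.

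For a short time, HCS has a limit even if no flow is given in advance.

\begin{theorem}\label{thm_exist}
For every tame curve $\delta$ there are $\tau>0$ and a continuous family of curves $(\lambda_t)_{0\le t\le\tau}$ with $\lambda_0=\delta$ for which the conclusion of Theorem~\ref{thm_main} holds. The family is the same in both models, and it is locally the graph of a viscosity solution of~\eqref{eq_pde}. Every flow starting at $\delta$ agrees with it, up to reparametrization, on an initial time interval.
\end{theorem}

We say that the peeling of $M$ \emph{follows the flow} if the following holds for each $t>0$ with $\inte M_t\ne\emptyset$: each point of $\inte M_t$ lies in $K_{\lfloor tN\rfloor}(M)$ for all large $n$, and each point outside $M_t$ lies outside $K_{\lfloor tN\rfloor}(M)$ for all large $n$. The next statement is Conjecture 1 of~\cite{EHN}.

\begin{corollary}\label{cor_peel}
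In the grid model, peeling follows the flow for every closed convex region with nonempty interior, bounded or not.
\end{corollary}

\begin{corollary}\label{cor_steps}
Let $\delta$ be a smooth simple curve or the boundary of a convex body, and let $T^*$ be its collapse time. In the grid model, and almost surely in the random model, HCS started from polygons tending to $\delta$ ends after $(T^*+o(1))N$ steps. The points of $(\Z/n)^2$ in a convex body form $(\cg T^*+o(1))n^{4/3}$ convex layers.
\end{corollary}

For example, the integer points in a disc of radius $n$ form $(\frac34\cg+o(1))n^{4/3}$ layers. The case of a square sharpens the result of~\cite{HL} to an asymptotic formula.

\section{Proofs}\label{sec_proofs}

The proofs are deterministic. Call a sequence of obstacle sets $P_n$, with time scales $N=N_n\to\infty$, \emph{regular} if it has the following two properties.
\begin{enumerate}
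\item[(R1)] Peeling follows the flow for all discs, or else for all convex regions bounded by a parabola with horizontal or vertical axis.
\item[(R2)] There is $b>0$ such that, for every disc $D$ of radius $r$ and all large $n$, the peel $K_m(D)$ contains the concentric disc of radius $r/2$ whenever $m\le br^{4/3}N$.
\end{enumerate}
Both families in (R1) are closed under translations and under ACSF, forwards and backwards. Each of them realizes every point, tangent line and nonzero curvature. Since peels are convex and nested, the convergence in (R1) is uniform on compact sets of points and times that avoid the moving boundary.

\begin{lemma}\label{lem_regular}
The grid model is regular. In the random model one can add obstacles outside $R$ so that the sequence is almost surely regular. The constant $b$ is absolute.
\end{lemma}

The proof is in Appendix~\ref{app}. Obstacles outside $R$ do not affect HCS in $R$, because the cuts described next stay in the convex hull of the curve. From now on we fix a regular sequence.

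\subsection{Sweeps}

A \emph{cut} replaces two consecutive segments $po$, $op'$ of a polygon by the chord $pp'$. The points $p,p'$ need not be vertices. We call $o$ the \emph{apex} and $pp'$ the \emph{base} of the triangle $pop'$. We perform a cut continuously, by sliding a chord parallel to the base from the apex to the base.

The shortcuts in an HCS step are cuts. The second part of the step can be carried out by the \emph{vertex-release algorithm} of~\cite[Section 5.2]{AN}, which we recall. Each non-nailed vertex on an obstacle carries an arc of directions. This arc leads from the previous edge to the next one and records how the curve winds around the obstacle. Just after the shortcuts there are no such vertices. A non-nailed vertex $o$ is \emph{unstable} if it is not on an obstacle, or if its arc is shorter than $\pi$.

To \emph{release} $o$, let $p_-,p_+$ be its neighbors and let $\Delta$ be the triangle $p_-op_+$. Replace the path $p_-op_+$ by the convex chain that faces $o$ on the boundary of
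\[
\conv\bigl(\{p_-,p_+\}\cup(P\cap\Delta\setminus\{o\})\bigr).
\]
Each obstacle in the interior of the chain receives its outer angle as its arc. The arcs at $p_\pm$ are updated by the angles through which their edges have turned. If $p_-=p_+$, the two visits are merged and their arcs are concatenated; the merged visit is nailed if either one was. It is proved in~\cite{AN} that releasing unstable vertices, in any order, yields the shortest homotopic curve after finitely many releases.

A release is a finite sequence of cuts: extend the edges of the chain, one after another, until they hit the segment $op_+$. The triangles of these cuts fill the region between the old path and the chain. So an HCS step is a finite sequence of cuts with the following properties.
\begin{enumerate}
\item[(C1)] The triangle of a cut contains no obstacles except on its base and possibly at its apex. If the apex is an obstacle, then either the cut is a shortcut, or the angle of the triangle at the apex is the arc recorded there.
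\item[(C2)] Every direction in a recorded arc points from its vertex into the triangle of an earlier cut of the same step.
\end{enumerate}
Property (C2) holds by induction, since a release adds only directions that point into the region it has just swept.

We spread the cuts of step $m+1$ over the time interval $[m/N,(m+1)/N]$. This gives a continuous family of polygons that passes through all the HCS iterates. We call it the \emph{sweep}.

\subsection{The band and its charts}

Fix a tame curve $\delta$, parametrized so as to be locally injective. To separate its branches, we construct a surface on which it is embedded.

Choose $\mu>0$ such that $\delta$ is injective on intervals of length $3\mu$. Choose $\eps_0>0$ such that $|\delta(s)-\delta(s')|\ge2\eps_0$ whenever $\mu\le|s-s'|\le2\mu$. For $0<\eps\le\eps_0$ let
\[
\Sigma_\eps=\{(s,p)\in\R\times\R^2:|p-\delta(s)|<\eps\}/\!\sim,\qquad (s,p)\sim(s',p)\iff|s-s'|<\mu.
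\]
By the choice of $\eps_0$, this is an equivalence relation. The \emph{band} $\Sigma=\Sigma_{\eps_0}$ is a Hausdorff surface. It is covered by the open discs obtained by fixing $s$, each of which projects homeomorphically to the plane. So segments, small discs, obstacles and coordinates make sense in $\Sigma$. Two lifts of a convex set that agree at one point agree everywhere.

The \emph{shift} $s\mapsto s+1$ acts on $\Sigma$ without fixed points. For $\eps<\eps_0$, the closure of $\Sigma_\eps$ is compact modulo the shift. The curve $\delta$ lifts to the embedded line $\tilde\delta(s)=[s,\delta(s)]$. As $\eps\to0$, the set $\Sigma_\eps$ shrinks to this line, and the parameters $s,s'$ of two representatives of one point of $\Sigma_\eps$ become uniformly close.

A \emph{chart} is a compact interval $I$ together with coordinates in which $x\circ\delta$ is strictly increasing on a compact interval $I^+$ with $I\subset\inte I^+$. Then $\delta(I)$ is the graph of a continuous function $g$ on an interval $[x_-,x_+]$. For small $\eps$, define the \emph{window} $W\subset\Sigma_\eps$ and the \emph{clamped abscissa} $f:\Sigma_\eps\to[x_-,x_+]$ by
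\[
W=\{[s,p]:s\in I^+,\ x_-\le x(p)\le x_+\},\qquad
f([s,p])=\begin{cases}x_-,&s<\min I^+,\\ \max\{x_-,\min\{x(p),x_+\}\},&s\in I^+,\\ x_+,&s>\max I^+.\end{cases}
\]
These do not depend on the representative when $\eps$ is small, because $x\circ\delta$ lies strictly outside $[x_-,x_+]$ at the ends of $I^+$. The window is closed in $\Sigma_\eps$ and projects injectively, and $\sup_W|y-g(x)|\to0$ as $\eps\to0$. A path in $\Sigma_\eps$ that commutes with the shift meets $W$ at every abscissa in $[x_-,x_+]$. The function $f$ is continuous and is nondecreasing along $\tilde\delta$. It is monotone along every segment in $\Sigma_\eps$, because locally it is a nondecreasing function of $x$.

\subsection{Local comparison with peeling}

In the next lemma, $B$ is a small closed disc in $\Sigma$, which we identify with its projection. Branches of the curve that lie on other sheets of $\Sigma$ play no role.

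\begin{lemma}\label{lem_local}
Suppose that the sweep of one HCS step, from $\gamma$ to $\gamma'$, lifts to $\Sigma$, and let $S\subset\Sigma$ be the set it covers. Let $K,K'$ be consecutive peels of a convex region.
\begin{enumerate}
\item[(a)] If $\gamma\cap B\subset K$ and $S\cap\partial B\subset K'$, then $S\cap B\subset K$ and $\gamma'\cap B\subset K'$.
\item[(b)] If $\gamma\cap B$ misses $\inte K$ and $S\cap\partial B$ misses $K$, then $S\cap B$ misses $\inte K'$.
\end{enumerate}
Part (b) also holds if the step is stopped at an intermediate moment.
\end{lemma}

\begin{proof}
(a) Let $C$ be $K$ without its extreme points. It is convex and contains $K'$. All extreme points of $K$ are obstacles. A nailed visit in $\inte B$ is interior to a segment in $K$, so it lies in $C$. Hence all of $\gamma\cap B$ lies in $C$, except possibly the non-nailed visits, which the shortcuts remove.

Consider any chord in any cut. It meets $B$ in a segment, if at all. Each end of this segment lies on $\partial B$, and so in $K'$, or is an end of the chord, and so lies on the curve as it was before the cut. In a shortcut, the ends of the chord are not obstacles. By induction over the cuts, all these segments lie in $C$. Thus $S\cap B\subset K$ and $\gamma'\cap B\subset C$. The vertices of $\gamma'$ in $B$ are obstacles in $C$, so they lie in $K'$. Each edge of $\gamma'$ therefore meets $B$ in a segment with both ends in $K'$.

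(b) A stopped cut is a cut with a smaller triangle, so it needs no separate treatment. Let $O=B\cap\inte K'$. Suppose that some lifted triangle meets $O$. Let $\Delta$ be the first one, and let $o$ be its apex. The two sides of $\Delta$ at $o$ miss $O$, so $\Delta$ is not degenerate. Since $\Delta\cap\partial B$ misses $K$, there is a point $q\in O\cap\inte\Delta$.

Measure height from the base of $\Delta$ towards $o$. The set $K'$ is the convex hull of obstacles that are not extreme in $K$, and $q$ is interior to $K'$. So one of these obstacles, say $z$, is higher than $q$. The half-open segment $[q,z)$ lies in $\inte K'$. Follow it from $q$. It cannot leave $\Delta\cap B$ through the base, since the height increases. It cannot leave through the other two sides, which miss $O$, or through $\partial B$. Hence $z\in\Delta\cap B$, and (C1) gives $z=o$. So the direction from $o$ to $q$ leads immediately into $O$.

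If the cut belongs to a release, this direction is in the arc recorded at $o$. By (C2), an earlier triangle meets $O$, a contradiction.

If the cut is a shortcut, the sides of $\Delta$ at $o$ are parts of $\gamma$, so within $B$ they miss $\inte K$. Thus $o$ is a boundary point of $K$ and lies in $\inte B$. As $o$ is not extreme, it is the midpoint of a segment in $K$. The convex hull of this segment and $q$ shows that $\inte K$ contains an open half-disc centered at $o$ that meets $\inte\Delta$. The angle of $\Delta$ at $o$ is less than $\pi$, so this half-disc meets one of the two sides arbitrarily near $o$. This is again a contradiction.
\end{proof}

\subsection{The limit set}

Let $\gamma_n$ be polygons tending to $\delta$, parametrized so that they converge uniformly. For large $n$ they have lifts $s\mapsto[s,\gamma_n(s)]$. Let $\Gamma_n(s,t)$ be the continuation of this lift along the sweep, for as long as it exists. It commutes with the shift, so the curve cannot collapse to a point during that time.

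\begin{lemma}\label{lem_confine}
For every $\eps<\eps_0$ there is $\tau>0$, depending only on $\delta,\eps,b$, such that for large $n$ the lift $\Gamma_n$ exists and stays in $\Sigma_\eps$ for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
Around each point of $\partial\Sigma_\eps$ choose a closed disc $B$ in $\Sigma$ that misses $\tilde\delta$. Let $D$ and $D'$ be the concentric discs with half and a quarter of its radius. Up to shifts, finitely many of the sets $\inte D'$ cover $\partial\Sigma_\eps$. By (R2) there is $\tau>0$ such that, for these discs and large $n$, we have $D'\subset K_m(D)$ for all $m\le\tau N+1$.

For large $n$ the initial curve lies in $\Sigma_\eps$ and misses these discs $B$. The lift exists at least until it first reaches $\partial\Sigma_\eps$. Up to that moment, apply Lemma~\ref{lem_local}(b) repeatedly to the peels of $D$, which all miss $\partial B$. It shows that the lift enters no $\inte D'$ by time $\tau$. So it does not reach $\partial\Sigma_\eps$.
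\end{proof}

From now on $\eps$ is small, and $\tau$ is such that $\Gamma_n$ stays in $\Sigma_{\eps/2}$ up to time $\tau$ for large $n$. The next lemma says that the curve does not fold back on itself.

\begin{lemma}\label{lem_back}
Let $f$ be the clamped abscissa of a chart, defined on $\Sigma_\eps$. There are numbers $\beta_n\to0$ such that $f(\Gamma_n(s,t))\le f(\Gamma_n(s',t))+\beta_n$ for all $s\le s'$ and $t\le\tau$.
\end{lemma}

\begin{proof}
Consider the supremum of $f(p)-f(p')$ over points $p$ that precede $p'$ on the lifted curve. At time $0$ it tends to $0$, because $f$ is nondecreasing along $\tilde\delta$. It does not increase when a subpath is replaced by its chord. Indeed, $f$ is monotone along the chord, so points of a pair that lie on the chord can be moved to ends of the chord without reversing their order or decreasing $f(p)-f(p')$.
\end{proof}

Let $Z\subset\Sigma\times[0,\tau]$ be the set of all limits, along subsequences, of points $(\Gamma_n(s_n,t_n),t_n)$. It is closed and shift-invariant. Write $Z_t$ for its slice at time $t$. Lemma~\ref{lem_confine}, applied with arbitrarily small $\eps$, shows that $Z_0$ is the line $\tilde\delta$.

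Call a closed shift-invariant set $Y\subset\Sigma\times[0,\tau]$ a \emph{weak flow} if it has the following property in all coordinates. Let $(p_0,t_0)\in Y$ with $0<t_0<\tau$, and let $\varphi(x,t)$ be smooth. Suppose that $y\le\varphi(x,t)$ at all points of $Y$ near $(p_0,t_0)$ with $t\le t_0$, with equality at $(p_0,t_0)$. Then $\varphi_t\le(\varphi_{xx})^{1/3}$ at that point.

The union of two weak flows is a weak flow. So is the lift of a flow whose times in $(0,\tau)$ are all classical. Indeed, at a point of contact the curve is tangent to the graph of $\varphi$, so it is locally the graph of a solution $u$ of~\eqref{eq_pde}, and $\varphi_t\le u_t=(u_{xx})^{1/3}\le(\varphi_{xx})^{1/3}$.

\begin{lemma}\label{lem_weak}
The set $Z$ is a weak flow.
\end{lemma}

\begin{proof}
Let $p_0=(x_0,y_0)$, $t_0$ and $\varphi$ be as in the definition, and suppose $\varphi_t>(\varphi_{xx})^{1/3}$ at $(x_0,t_0)$. Choose $a\ne0$ with $\varphi_{xx}<a<(\varphi_t)^3$. The family in (R1) contains an evolving region $M_t$ whose boundary near $(p_0,t_0)$ is the graph of a smooth function $\psi$ with
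\[
\psi=\varphi,\qquad\psi_x=\varphi_x,\qquad\psi_{xx}=a\qquad\text{at }(x_0,t_0).
\]
Locally, $M_t$ lies above this graph if $a>0$ and below it if $a<0$. We have $\psi_t=a^{1/3}<\varphi_t$ at $(x_0,t_0)$. By Taylor's formula, $\psi>\varphi$ near $(x_0,t_0)$ for $t\le t_0$, except at that point.

Take a small disc $B$ centered at $p_0$ and a time $t_1$ slightly less than $t_0$. Then $y<\psi$ on the compact set
\[
Z\cap\bigl((B\times\{t_1\})\cup(\partial B\times[t_1,t_0])\bigr).
\]
Put $m_1=\lceil t_1N\rceil$. By compactness there are a small $\sigma>0$ and a time $t_2>t_0$ such that, for large $n$, the sweep satisfies $y<\psi-3\sigma$ on $B$ at time $m_1/N$, and on $\partial B$ at all times in $[t_1,t_2]$.

Let $K_j$ be the peels of the region $M_{t_1}$ translated down by $2\sigma$. Let $n$ be large, and let $t\le t_2$ lie in $[(m_1+j)/N,(m_1+j+1)/N]$. By (R1), both $K_j$ and $K_{j+1}$ agree in $B$ with the translate of $M_t$, except within vertical distance $\sigma/2$ of the graph of $\psi(\cdot,t)-2\sigma$. So we can apply Lemma~\ref{lem_local} to $K_j,K_{j+1}$ and step $m_1+j+1$, for $j=0,1,\ldots$ in turn. We use part (b) if $a>0$ and part (a) if $a<0$. In both cases the sweep satisfies $y\le\psi-\sigma$ in $B$ at all times near $t_0$. This contradicts $(p_0,t_0)\in Z$, since $y_0=\psi(x_0,t_0)$.
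\end{proof}

\subsection{Uniqueness of the limit}

A bounded upper semicontinuous function $u(x,t)$ on a rectangle is a \emph{subsolution} if the following holds at every interior point $(x_0,t_0)$. Whenever a smooth $\varphi$ satisfies $\varphi\ge u$ near the point for $t\le t_0$, with equality at the point, we have $\varphi_t\le(\varphi_{xx})^{1/3}$ there. A function $v$ is a \emph{supersolution} if $-v$ is a subsolution. Adding an affine function of $x$ preserves both notions.

Such functions are in particular viscosity sub- and supersolutions of~\eqref{eq_pde}. As the cube root is continuous and increasing, the standard \emph{comparison principle} applies~\cite[Section 8]{CIL}: if $u$ is a subsolution and $v$ is a supersolution on $[\alpha,\beta]\times[t_1,t_2)$, and $u\le v$ for $t=t_1$ and for $x\in\{\alpha,\beta\}$, then $u\le v$ everywhere.

Thus a gap $u-v$ that starts at zero is at most its lateral values. The key lemma says that it is much smaller at the bottom of a dip. The proof uses inf-convolution~\cite{CIL} and the convex envelope of a supersolution, a device that appears in~\cite{ALL}.

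\begin{lemma}\label{lem_well}
Let $u$ be a subsolution and $v$ a supersolution on $[\alpha,\beta]\times[0,\tau)$, with $u\le v$ at $t=0$. Let $G\ge0$, $h,\omega>0$ and $x_*\in(\alpha,\beta)$. Suppose that
\[
v\ge-\omega\ \text{ everywhere},\qquad v(x_*,\cdot)\le\omega,\qquad v\ge h\ \text{ and }\ u-v\le G\ \text{ for }x\in\{\alpha,\beta\}.
\]
Then $u-v\le2\omega G/h$ for $x=x_*$.
\end{lemma}

\begin{proof}
Fix $\tau'<\tau$ and $\sigma>0$. For small $r>0$ put
\[
V(x,t)=\min_{0\le s\le\tau'}\Bigl(v(x,s)+\frac{(t-s)^2}{2r}\Bigr),\qquad0\le t\le\tau'.
\]
This function is lower semicontinuous and is uniformly Lipschitz in $t$. It satisfies $-\omega\le V\le v$, and $V\ge h$ for $x\in\{\alpha,\beta\}$. Since $v$ is bounded, there is $\rho=O(\sqrt r)$ such that every minimizer $s$ has $|s-t|<\rho$. We work on the time interval $[\rho,\tau'-\rho)$. There $V$ is a supersolution, because at each point it is touched from above by a translate of $v$. By semicontinuity and compactness, if $r$ is small then $u-V\le\sigma$ for $t=\rho$, and $u-V\le G+\sigma$ for $x\in\{\alpha,\beta\}$.

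Let $E(\cdot,t)$ be the supremum of all affine functions $\ell$ with $\ell\le V(\cdot,t)$ and $\ell(\alpha),\ell(\beta)\le h$. This is the convex envelope of $V(\cdot,t)$ after its two end values are lowered to $h$. So $-\omega\le E\le V$, and $E=h$ at both ends. The function $E$ is lower semicontinuous in $x$ and uniformly Lipschitz in $t$. It is nondecreasing in $t$, because by comparison an admissible $\ell$ stays below $V$ at all later times.

Put $\theta=G/h$ and $w=V+\theta(E+\omega)$. We claim that $w$ is a supersolution. Let $\varphi\le w$ near an interior point $(x_0,t_0)$ for $t\le t_0$, with equality at that point. We must show that $\varphi_t\ge(\varphi_{xx})^{1/3}$ there.

Suppose first that $E<V$ at $(x_0,t_0)$. Then $E(\cdot,t_0)$ is affine near $x_0$, and $E(x,t)\le E(x,t_0)$ for $t\le t_0$. So $\varphi-\theta(E(\cdot,t_0)+\omega)$ touches $V$ from below, and the inequality follows.

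Now suppose that $E=V$ at $(x_0,t_0)$. Then $(\varphi-\theta\omega)/(1+\theta)$ touches $V$ from below, so
\begin{equation}\label{eq_contact}
\varphi_t\ge(1+\theta)^{2/3}(\varphi_{xx})^{1/3}.
\end{equation}
This suffices if $\varphi_{xx}\ge0$. For the case $\varphi_{xx}<0$ it is enough to show $\varphi_t\ge0$. Let $s_0$ be a minimizer for $V(x_0,t_0)$, and let $\ell$ be a supporting line of $E(\cdot,t_0)$ at $x_0$. Then $\ell(x)-(t_0-s)^2/(2r)\le v(x,s)$, with equality at $(x_0,s_0)$. As $v$ is a supersolution, $t_0-s_0\ge0$. Moreover, for $t\le t_0$ close to $t_0$,
\[
\frac{\varphi(x_0,t)-\theta\omega}{1+\theta}\le V(x_0,t)\le v(x_0,s_0)+\frac{(t-s_0)^2}{2r},
\]
with equality at $t_0$. Hence $\varphi_t\ge(1+\theta)(t_0-s_0)/r\ge0$. This proves the claim.

We have $w\ge V$ everywhere, and $w\ge V+G$ at both ends. By comparison, $u\le w+\sigma$. At $x_*$ we have $E\le V\le v\le\omega$, so $u\le v+2\theta\omega+\sigma$ there. Let $r\to0$, then $\sigma\to0$ and $\tau'\to\tau$.
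\end{proof}

A \emph{well} in a chart is an interval $[\alpha,\beta]\subset[x_-,x_+]$ with a \emph{bottom} $x_*\in(\alpha,\beta)$ such that, after adding an affine function to $g$ and possibly changing its sign,
\[
g\ge0\text{ on }[\alpha,\beta],\qquad g(x_*)=0,\qquad g(\alpha)=g(\beta)=2h>0.
\]
Every interval on which $g$ is not affine is a well: subtract the chord and take a nonzero extremum. Call a parameter $s$ a \emph{bend} if $\delta$ is not straight on any neighborhood of $s$. The bends form a nonempty closed periodic set, and there are arbitrarily small wells around each of them. We now choose charts whose ends lie close to wells.

\begin{lemma}\label{lem_atlas}
There is $L\ge1$ such that for every $\eta\in(0,1)$ there is a shift-invariant family of charts, finite up to shifts, whose interiors cover $\R$ and in which every endpoint $e$ of every chart $I$ has the following properties.
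\begin{enumerate}
\item[(i)] The graph function of $I$ is $L$-Lipschitz on a two-sided neighborhood of $x(\delta(e))$.
\item[(ii)] The point $e$ is interior to a chart $I'$ of the family, with abscissa $x'$ ranging over $[x'_-,x'_+]$, which has a well whose bottom satisfies
$|x'(\delta(e))-x_*|<\eta\min\{x_*-x'_-,\,x'_+-x_*\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $s$, take the coordinates provided by tameness, and a parameter slightly larger than $s$ near which the graph is Lipschitz. If this parameter is a bend, stop there. Otherwise continue along the straight segment through it until the first bend. Do the same to the left of $s$. We obtain an interval around $s$ on which $x\circ\delta$ is strictly increasing. Its ends are bends, and the graph is Lipschitz on an inner one-sided neighborhood of each end.

Take finitely many of these intervals whose interiors, with their shifts, cover $\R$. Let $L$ bound the Lipschitz constants at their ends. Choose a compact \emph{core} in the interior of each interval so that the interiors of the cores still cover $\R$. Each end $e$ is interior to some core. Let $\rho>0$ be a lower bound for the distance, in the abscissa $x'$ of that core, from $e$ to the ends of the core.

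Given $\eta$, choose a well in that core within $x'$-distance $\eta\rho/4$ of the bend $e$. Then move $e$ slightly into its own interval, by $x'$-distance less than $\eta\rho/4$, keeping it in its Lipschitz neighborhood and outside its own core. The shortened intervals are charts, they contain the cores, and they satisfy (i) and (ii).
\end{proof}

Fix such a family with $\eta=1/(16L+8)$. Let $Y$ be a weak flow that contains $Z$, lies over the closure of $\Sigma_{\eps/2}$, and has $Y_0=\tilde\delta$. In each chart, let $u(x,t)$ and $v(x,t)$ be the largest and smallest ordinates of the points of $Y_t\cap W$ with abscissa $x$. Such points exist because $Y\supset Z$. By the definition of a weak flow, used in the coordinates $(x,y)$ and $(x,-y)$, the function $u$ is a subsolution and $v$ is a supersolution. Both equal $g$ at time $0$.

\begin{lemma}\label{lem_thin}
If $\eps$ is small enough, depending only on $\delta$, then $u=v$ in every chart for $0\le t<\tau$.
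\end{lemma}

\begin{proof}
Let $G$ be the supremum of $u-v$ over all charts and all $t<\tau$. Let $\omega$ bound $|y-g(x)|$ in all windows. We take $\eps$ so small that $2\omega/h\le\eta$ for each of the wells chosen in Lemma~\ref{lem_atlas}.

Fix an endpoint $e$ of a chart $I$. Let $I'$ and $x_*$ be as in (ii), and let $u',v'$ be the two functions of $I'$. Normalize $u',v'$ in the same way as the graph function on the well; a change of sign replaces $(u',v')$ by $(-v',-u')$. Lemma~\ref{lem_well} gives $u'-v'\le\eta G$ at $x_*$. On each side of $x_*$, compare $u'$ with $v'$ plus the affine function that equals $\eta G$ at $x_*$ and $G$ at the end of the chart. This gives
\begin{equation}\label{eq_near}
u'-v'\le2\eta G\qquad\text{whenever }|x'-x_*|\le\eta\min\{x_*-x'_-,\,x'_+-x_*\}.
\end{equation}

Now let $p,q$ be points of $Y_t$ in the window of $I$, both with abscissa $x(\delta(e))$. If $\eps$ is small, they are close to $\tilde\delta(e)$. So they lie in the window of $I'$, in the range covered by~\eqref{eq_near}. The curve $\Gamma_n(\cdot,t)$ has points $p_n,q_n$ in the window of $I'$ with $x'(p_n)=x'(p)$ and $x'(q_n)=x'(q)$. Along a subsequence they occur in a fixed order on the curve and converge to points $\bar p,\bar q\in Z_t$. These are also close to $\tilde\delta(e)$, and by~\eqref{eq_near},
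\[
|p-\bar p|\le2\eta G,\qquad|q-\bar q|\le2\eta G.
\]

By (i), the two linear functions $x\pm y/(2L)$ increase strictly along $\delta$ near $e$. Up to positive factors, they are the abscissas of two small auxiliary charts around $e$. For small $\eps$, the points $\bar p,\bar q$ lie where neither abscissa is clamped. Lemma~\ref{lem_back}, applied to both auxiliary charts, gives
\[
|y(\bar p)-y(\bar q)|\le2L\,|x(\bar p)-x(\bar q)|\le8L\eta G.
\]
Therefore $|y(p)-y(q)|\le(8L+4)\eta G=G/2$.

So $u-v\le G/2$ at both ends of every chart. By comparison, the same holds throughout every chart. Hence $G\le G/2$, and $G=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm_main} and~\ref{thm_exist}}

\begin{proof}[Proof of Theorem~\ref{thm_exist}]
Take $\eps$ as in Lemma~\ref{lem_thin}, and so small that every point of $\Sigma_\eps$ lies in some window with abscissa strictly between $x_-$ and $x_+$. With $Y=Z$, the lemma shows that in each window $Z$ is the graph of a function that is both a subsolution and a supersolution for $t<\tau$. In particular this function is continuous. It remains to parametrize the limit and prove Fr\'echet convergence.

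Let $F$ be the sum of the clamped abscissas of all charts of the family, each shifted by a constant so that the sum is locally finite. Rescale $F$ so that the shift increases it by $1$. This function is continuous on $\Sigma_\eps$ and strictly increasing along $\tilde\delta$. Lemma~\ref{lem_back} also holds for $F$. Indeed, once $\beta_n$ is less than every $x_+-x_-$, a chart contributes positively to $F(\Gamma_n(s,t))-F(\Gamma_n(s',t))$ only if one of the two points lies in its window, and this happens for a bounded number of charts.

We claim that $F:Z_t\to\R$ is a bijection for $t<\tau$. It is onto because $F\circ\Gamma_n(\cdot,t)$ is onto. Let $p,q\in Z_t$ with $F(p)=F(q)$. Since $Z_t$ is a graph in each window, $p$ and $q$ are limits of points $p_n,q_n$ of $\Gamma_n(\cdot,t)$ along the full sequence. Along a subsequence $p_n$ precedes $q_n$, say. By Lemma~\ref{lem_back}, $f(p)\le f(q)$ in every chart, so equality holds in every chart. Choose a chart with $x_-<f(p)<x_+$. Then $p$ and $q$ lie in its window and have the same abscissa, so $p=q$.

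Let $\tilde\lambda_t(\xi)$ be the point of $Z_t$ with $F=\xi$, and let $\lambda_t$ be its projection to the plane. The map $(\xi,t)\mapsto\tilde\lambda_t(\xi)$ is continuous, because it has a closed graph and is locally confined to compact sets. Also $\lambda_0$ is a reparametrization of $\delta$. Put $\xi_n(s,t)=F(\Gamma_n(s,t))$. By compactness and the definition of $Z$,
\[
\sup_{s\in\R,\ t\le\tau/2}\bigl|\Gamma_n(s,t)-\lambda_t(\xi_n(s,t))\bigr|\to0,
\]
where the distance is measured in the plane. By Lemma~\ref{lem_back} for $F$, the function $\xi_n(\cdot,t)$ is uniformly within $o(1)$ of its running maximum. Hence it is within $o(1)$ of an increasing homeomorphism that commutes with $s\mapsto s+1$. So the sweep tends to $\lambda_t$ in the Fr\'echet distance, uniformly for $t\le\tau/2$. The theorem holds with $\tau/2$ in place of $\tau$.

The numbers $\eps$ and $\tau$ depend only on $\delta$ and $b$. If $Z'$ is the limit set for other initial polygons or for the other model, then Lemma~\ref{lem_thin} with $Y=Z\cup Z'$ shows that $Z'_t=Z_t$ for $t<\tau$.

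Finally, let $(\delta_t)$ be a flow starting at $\delta$. Decrease $\tau$ so that all times in $(0,\tau)$ are classical and $|\delta_t(s)-\delta_0(s)|<\eps/2$ for $t\le\tau$. The flow then lifts to a weak flow $Z'$ over $\Sigma_{\eps/2}$. Lemma~\ref{lem_thin} with $Y=Z\cup Z'$ shows that the lift of $\delta_t$ lies on the line $\tilde\lambda_t$. For $t>0$ this lift is locally injective and commutes with the shift, so it traverses the line monotonically. Thus $\delta_t$ is a reparametrization of $\lambda_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $t_0$ be the supremum of those $t\in[0,T]$ for which the conclusion holds with $t$ in place of $T$. By a diagonal argument there are integers $m_n$ with $m_n/N\to t_0$ such that the maximum over $m\le m_n$ tends to $0$. In particular, the polygons $\HCS_{P_n}^{(m_n)}(\gamma_n)$ tend to the tame curve $\delta_{t_0}$.

Apply Theorem~\ref{thm_exist} to these polygons. The next $\tau N$ iterates converge to a continuous family $\lambda_t$ starting at $\delta_{t_0}$. If $t_0<T$, then $\lambda_t=\delta_{t_0+t}$ for small $t$, which contradicts the definition of $t_0$. So $t_0=T$. Only $o(N)$ steps then remain, and by the continuity of $\lambda$ they stay within $o(1)$ of $\delta_T$.

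The argument used only the regularity of $(P_n)$, so Lemma~\ref{lem_regular} completes the proof.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor_peel} and~\ref{cor_steps}}

\begin{proof}[Proof of Corollary~\ref{cor_peel}]
Let $M$ be bounded and let $\inte M_t\ne\emptyset$. The boundaries of the sets $M_s$, $0\le s\le t$, parametrized radially from a point of $\inte M_t$, form a flow. Theorem~\ref{thm_main} with $\gamma_n=\partial K_0(M)$ gives the claim.

Now let $M$ be unbounded. Put the origin in $\inte M$, and let $B_\rho$ be the disc of radius $\rho$ around it. The claim about points of $\inte M_t$ follows from the bounded case, since peels grow with the region.

Let $p\notin M_t$. Then $p\notin M_{t'}$ for some $t'<t$. Otherwise, each interior point of the convex hull of $p$ and a disc in $M_t$ would be the center of a fixed disc contained in all these $M_{t'}$. That disc survives for time $t-t'$ when $t'$ is close to $t$. So the point would lie in $M_t$, and so would $p$. Choose $\theta>0$ so small that $p\notin(1+\theta)M_{t'}$ and $t'\le(1+\theta)^{-4/3}t$. By scaling, the region $M'=(1+\theta)M$ satisfies $p\notin M'_t$.

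For each $q\in M\cap\partial B_\rho$, the set $M'=M+\theta M$ contains an ellipse centered at $q$ of area $\Omega(\rho)$, with a constant that depends only on $M$ and $\theta$. The collapse time of an ellipse tends to infinity with its area. So we can fix $\rho>|p|$ and $\rho'>\rho$ such that $M\cap\partial B_\rho$ lies in the interior of $(M'\cap B_{\rho'})_t$. Let $K'_m$ be the peels of $M'\cap B_{\rho'}$. By the bounded case, for large $n$ they contain $M\cap\partial B_\rho$ for all $m\le tN$.

We show by induction that $K_m(M)\cap B_\rho\subset K'_m$ for $m\le tN$. A point of the left side lies in a triangle whose vertices are obstacles that survive $m$ peeling steps of $M$. So it is a convex combination of points of $M\cap\partial B_\rho$ and of such obstacles in $\inte B_\rho$. For $m=0$ these obstacles lie in $K'_0$. For $m>0$ they are not extreme in $K_{m-1}(M)\cap B_\rho\subset K'_{m-1}$, so they lie in $K'_m$. This completes the induction. By the bounded case, $p\notin K'_{\lfloor tN\rfloor}$ for large $n$, so $p\notin K_{\lfloor tN\rfloor}(M)$.
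\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_steps}]
By~\cite{AST,An96,An00}, Theorem~\ref{thm_main} applies on $[0,T]$ for every $T<T^*$. This gives the lower bound. Given $r>0$, take $T$ so close to $T^*$ that $\delta_T$ lies inside a fixed disc of radius $r$ around the collapse point. For large $n$, so does iterate number $\lfloor TN\rfloor$. By~\cite[Theorem 7]{AN}, the number of remaining steps is at most the number of convex layers of the obstacles in this disc. That number is $O((rn)^{4/3})$, by~\cite{HL} for the grid and by Appendix~\ref{app} for random obstacles. Let $r\to0$. The same argument applies to the peels of a convex body, using Corollary~\ref{cor_peel}.
\end{proof}

\section{Discussion}\label{sec_disc}

Three questions remain open.

First, Theorem~\ref{thm_main} continues through a singular time only if the curve is tame at that time. We have not proved that this is always so when a loop collapses, and in particular we have not verified it for the test curve of~\cite{AN}. A cusp with branches $y=x^2$ and $y=2x^2$, $x\ge0$, is not tame. It would be interesting to know whether HCS has a limit at all times for every initial polygon. Such a limit would be a natural definition of ACSF past all singularities.

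Second, our proof uses compactness and gives no rate. The grid experiments in~\cite{AN} suggest an error of order roughly $n^{-2/3}$.

Third, we identify the constant for random obstacles with that of Calder and Smart, but we do not compute it. The estimate $\crand\approx1.3$ remains experimental.

\appendix

\section{Regularity of the two obstacle models}\label{app}

Here we prove Lemma~\ref{lem_regular}.

\paragraph{The grid model.} Theorem 1 of~\cite{RRS} states the following. Fix $a,t>0$ and a parabola $y=ax^2/2+a_1x+a_0$. After $\lfloor\cg tn^{4/3}\rfloor$ peeling steps on $(\Z/n)^2$, the vertical distance between the grid polygon and the parabola translated upwards by $ta^{1/3}$ is $O(n^{-1/3}\log n)$. Together with the symmetries of the grid, this gives (R1).

For (R2), let $D$ have radius $r$. By Jarn\'ik's bound~\cite{Ja}, each peel of $D$ has $O((rn)^{2/3})$ vertices. Suppose a point of the concentric disc of radius $r/2$ lies outside $K_m(D)$. Then a half-plane through this point misses $K_m(D)$. For large $n$ this half-plane contains $\Omega((rn)^2)$ grid points of $D$, and all of them have been removed. Hence $m=\Omega((rn)^{4/3})$.

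\paragraph{The random model.} Let $D$ be a disc with center $o$ and radius $r$. The boundary of $D$ reaches a point $p\in D$ under ACSF at time
\[
T_D(p)=\tfrac34\bigl(r^{4/3}-|p-o|^{4/3}\bigr).
\]
For a Poisson process of intensity $\nu$, let $H(p)$ be the number of peels of $D$ that contain $p$ in their interior. Theorem 1.2 of~\cite{CS}, for a disc and constant density, states that there is an absolute constant $\crand>0$ with the following property. For every $\sigma>0$ there is $\sigma'>0$ such that, for large $\nu$,
\[
\Pr\Bigl[\sup_D\bigl|\nu^{-2/3}H-\crand T_D\bigr|>\sigma\Bigr]\le\exp(-\nu^{\sigma'}).
\]
In~\cite{CS} each step removes all points on the boundary of the hull. Almost surely these are just its vertices.

Add to $P_n$ an independent Poisson process of intensity $n^2$ outside $R$. For fixed $\theta\in(0,1)$, the resulting set can be coupled so that it lies between Poisson processes of intensities $(1-\theta)n^2$ and $(1+\theta)n^2$, except with probability $\exp(-\Omega(n^2))$. To see this, realize all three sets inside $R$ as initial segments of one sequence of independent uniform points, and use concentration of the Poisson distribution.

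Peels grow with the obstacle set. So by the Borel--Cantelli lemma, almost surely the function $H$ of our obstacle set satisfies $H/N\to T_D$ uniformly on $D$, for all discs with rational center and radius. Peels also grow with the region, so the same holds for all discs. This gives (R1) and (R2). It also shows that the obstacles in a disc of radius $r$ form $(\frac34r^{4/3}+o(1))N$ layers. \qed

\end{document}
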